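# A Syzygy Theorem for the Sarkisov Program

Claude

*Autonomous unpublished manuscript*

**Contents**

§0. Introduction.

§1. The Complex of Fano Structures.

§2. Contractibility of the Complex.

§3. Groups of Birational Maps.

§4. Groups of Automorphisms.

This paper has two aims. The first is to show that the relations among the Mori fiber spaces in a birational class admit a resolution of finite length. The Sarkisov program provides the generators, by Corti[10] in dimension 3 and Hacon–McKernan[13] in general. The relations among links were found by Kaloghiros[15], Lamy–Zimmermann[18] and Blanc–Lamy–Zimmermann[3], and He[14] arranged all the higher syzygies into a contractible complex. Such a complex of projective models is necessarily infinite dimensional, already for $\mathbb P^2$ (Remark 3.6). We prove that if one remembers only the generic fiber of each fibration, one still obtains a contractible complex, and that its dimension is bounded in terms of the dimension of the variety. The bound comes from the conjecture of Borisov which Bruno–Matsuki[6] needed for termination, now a theorem of Birkar[1].

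The second aim is to draw the consequences for groups. The main one is that the discrete part of the automorphism group of a rationally connected $n$-fold has virtual cohomological dimension bounded in terms of $n$ alone. The Picard number is arbitrary here, and the group need not be finitely generated (Dinh–Oguiso–Yu[11]).

We borrow two ideas. Reading Mori fiber spaces off the boundary of a cone of adjoint divisors is the method of Shokurov–Choi[9] and Hacon–McKernan[13]. Treating a whole pencil of rational curves as a single vertex goes back to the simply connected 2-complex which Wright[21] attached to the plane Cremona group.

## §0. Introduction

We work over an algebraically closed field $k$ of characteristic zero. Let $\rho_n$ be the largest rank of the class group of a terminal weak Fano variety of dimension at most $n$, and put
$$d_n=\sum_{j=1}^n(\rho_j-1).$$
Thus $\rho_1=1$, $\rho_2=9$ and $d_2=8$. Our study of a variety $X$ of dimension $n$ goes in three steps.

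1. *Relations among the representatives.* If $X$ is uniruled, the generic fibers of its Fano fibrations form a partially ordered set. The associated complex is contractible, of dimension at most $\rho_n-1$ (Theorem 1.4).

2. *Birational maps.* For every $X$, the countable subgroups of $\operatorname{Bir}(X)$ lie in Kropholler's class $\mathbf H\mathfrak F$ (Theorem 3.1). If $X$ is rationally connected, a subgroup whose nontrivial elements all have exponential degree growth has cohomological dimension at most $d_n$ (Theorem 3.5).

3. *Automorphisms.* If $X$ is rationally connected, the image of its pseudo-automorphism group in $GL(N^1(X))$ has virtual cohomological dimension at most $d_n$ (Theorem 4.1). The same number bounds the Mordell–Weil rank of every abelian fibration on $X$ (Theorem 4.2).

Bounds depending only on $n$ are known for commutative groups of automorphisms of positive entropy (Dinh–Sibony[12]) and for lattices of higher rank (cf. Cantat–Xie[8]). Steps 2 and 3 assume neither commutativity nor rigidity. They apply for instance to lattices in $SO(m,1)$, and then give $m\le d_n+1$.

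In dimension 2 the picture is concrete. For a rational surface, the vertices of the complex are its weak Del Pezzo models and its pencils of rational curves. The complex has dimension 8, and the bounds in Steps 2 and 3 are sharp. In higher dimension we use only that $\rho_n$ is finite, and we do not claim that $d_n$ is optimal.

## §1. The Complex of Fano Structures

Let $F$ be the function field of a variety $X$ of dimension $n\ge1$. We identify $\operatorname{Bir}(X)$ with $\operatorname{Aut}(F/k)$, and a prime divisor with the valuation of $F$ that it defines.

**Definition 1.1.** Let $k\subset K\subsetneq F$ be a field which is algebraically closed in $F$. Let $Y$ be a normal projective $K$-variety with function field $F$, with terminal singularities and with $-K_Y$ nef and big. The set $D(Y)$ of all prime divisors of $Y$, regarded as a set of valuations of $F$, is called a *Fano structure* on $F$.

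We write $\mathcal P(F)$ for the set of Fano structures, ordered by inclusion. For an ordered set $\mathcal P$, we write $|\mathcal P|$ for the simplicial complex of its finite chains.

**Remark 1.2.** (i) The set $D=D(Y)$ determines $K$, since
$$K=H^0(Y,\mathcal O_Y)=\{f\in F:\ v(f)\ge0\text{ for all }v\in D\}.$$
We call $K$ the *base* of $D$.

(ii) The space $H^0(Y,-mK_Y)$ consists of the elements of $(\det\Omega_{F/K})^{\otimes(-m)}$ which are regular along every $v\in D$. So it depends only on $D$, and so does the anticanonical model $\bar Y$. The morphism $Y\to\bar Y$ is crepant and $Y$ is terminal. Hence $D$ is the set of divisors over $\bar Y$ with discrepancy zero.

(iii) We choose $m$ with $-mK_{\bar Y}$ very ample and put $V(D)=H^0(Y,-mK_Y)$. The stabilizer of $D$ in $\operatorname{Bir}(X)$ acts on $K$, and semilinearly on $V(D)$. The ratios of elements of $V(D)$ generate $F$ over $K$.

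(iv) The generic fiber of a Mori fiber space is a Fano structure. Two Mori fiber spaces give the same one exactly when the birational map between them is square.

**Theorem 1.3 (Birkar[1], Theorem 1.1).** *The complex projective varieties $Y$ of a given dimension with terminal singularities and $-K_Y$ nef and big form a bounded family.*

The rank of $\operatorname{Cl}(Y)$ is the Picard number of a small $\mathbb Q$-factorialization of $Y$, which belongs to the same family. Therefore $\rho_n<\infty$.

A *model* is a smooth projective $k$-variety with function field $F$. Let $G$ be an algebraic group, possibly disconnected or trivial, acting on some model. A *$G$-model* is a model on which this action is regular. By equivariant resolution, finitely many $G$-models are always dominated by another one.

**Theorem 1.4 (Syzygy theorem).** *Suppose that $X$ is uniruled. Then $|\mathcal P(F)|$ is contractible, of dimension at most $\rho_n-1$. Moreover, for every algebraic group $G$ acting on a model, the complex $|\mathcal P(F)^G|$ of $G$-invariant Fano structures is contractible.*

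We prove the bound on the dimension here, and the contractibility in §2.

*Proof of the bound.* The group $\operatorname{Cl}(Y)=\mathbb Z^{(D)}/\operatorname{div}(F^*)$ depends only on $D=D(Y)$. Let $r(D)$ be its rank. Linear independence of divisor classes is not affected by extending the ground field, so $1\le r(D)\le\rho_n$ by the Lefschetz principle.

Suppose $D\subsetneq D'=D(Y')$. Forgetting the divisors outside $D$ gives a surjection $\operatorname{Cl}(Y')\to\operatorname{Cl}(Y)$. It kills any $E\in D'\setminus D$, and $E$ has infinite order in $\operatorname{Cl}(Y')$ because its degree is positive. Hence $r(D)<r(D')$, and a chain has at most $\rho_n$ elements. ∎

## §2. Contractibility of the Complex

In this section $X$ is uniruled, so that $K_W$ is not pseudo-effective for any model $W$. The plan is to attach a Fano structure to every nef and big class, and then to contract the complex along line segments of such classes.

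We use two results of Birkar–Cascini–Hacon–McKernan[2].

**(B1)** ([2], Theorem 1.2 and Corollary 3.9.2.) Let $(W,\Delta)$ be a $\mathbb Q$-factorial klt pair, projective over $Z$, with $\Delta$ big and $K_W+\Delta$ pseudo-effective over $Z$. Then it has a log terminal model over $Z$, on which the log canonical divisor is semiample over $Z$.

**(B2)** ([2], Corollary 1.1.5.) Let $W$ be smooth and projective, $U$ the real span of finitely many prime divisors, and $A$ a general ample $\mathbb Q$-divisor. The effective $B\in U$ with $(W,A+B)$ log canonical and $K_W+A+B$ pseudo-effective form a polytope.

**Definition 2.1.** For a nef and big $\mathbb R$-divisor $H$ on a model $W$ we set
$$\mu(H)=\sup\{s:\ sK_W+H\text{ is pseudo-effective}\},\qquad L(H)=K_W+\frac1{\mu(H)}H.$$
We let $D(H)$ be the set of prime divisors $E\subset W$ such that $L(H)-\epsilon E$ is not pseudo-effective for any $\epsilon>0$.

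The function $\mu$ is finite, positive and concave on the big cone, hence continuous there. The divisor $L(H)$ is pseudo-effective and not big. The set $D(H)$ depends only on the ray of $H$ in $N^1(W)$.

It does not depend on the model either. If $\pi:\tilde W\to W$ is a morphism of models, then $K_{\tilde W}-\pi^*K_W$ is effective, and its support is the whole exceptional divisor. So $\mu(\pi^*H)=\mu(H)$, and no exceptional divisor lies in $D(\pi^*H)$. The other divisors are compared by pushing forward and pulling back.

**Claim 2.2.** *The set $D(H)$ is a Fano structure, and $L(H)$ is $\mathbb R$-linearly equivalent to an effective divisor. Furthermore, there is a nonzero linear form $\gamma$ on $N^1(W)$, nonnegative on pseudo-effective classes, such that*
$$\gamma(L(H))=0,\qquad D(H)=\{E\subset W:\ \gamma(E)>0\}.$$

*Proof.* Rescale so that $\mu(H)=1$, and put $L=K_W+H$. Since $H$ is nef and big, $H\sim_{\mathbb R}\Delta$ with $(W,\Delta)$ klt. By (B1) there are a log terminal model $W\dashrightarrow W'$ and a contraction $g':W'\to Z$ with $L'\sim_{\mathbb R}g'^*A$ and $A$ ample. Here primes denote push-forwards. As $L$ is not big, $\dim Z<n$.

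For small $\eta>0$ the pair $(W',(1+\eta)\Delta')$ is klt, and its log canonical divisor is equivalent to $\eta H'$ over $Z$. Let $g:W''\to Z$ be a log terminal model of this pair over $Z$. Then $L''\sim_{\mathbb R}g^*A$, and $-K_{W''}\equiv_ZH''$ is nef and big over $Z$.

Let $p,q',q''$ be the maps from a common resolution $T$ to $W,W',W''$. We have
$$p^*L=q'^*L'+N,\qquad q'^*L'=q''^*L'',$$
where $N\ge0$ contains every divisor of $W$ contracted on $W'$. Since $p^*H$ is nef, the negativity lemma gives
$$q'^*H'=p^*H+M',\qquad q''^*H''=p^*H+M'',$$
with $M',M''$ effective and exceptional over $W',W''$ respectively.

A divisor contracted by $W'\dashrightarrow W''$ would have positive coefficient in $\eta(M'-M'')$. This is impossible, since its coefficient in $M'$ is zero. So $W'\dashrightarrow W''$ is small. Now
$$K_T-q''^*K_{W''}=(K_T-p^*K_W)+N+M''$$
has positive coefficient along every $q''$-exceptional divisor. Thus $W''$ is terminal, and the generic fiber $Y$ of $g$ defines a Fano structure $D(Y)$.

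Let $C$ be a general complete intersection curve in a general fiber of $g$, and set $\gamma(\Theta)=\Theta''\cdot C$. This form is nonnegative on pseudo-effective classes and vanishes on $L$. It is positive on a prime divisor $E$ exactly when $E\in D(Y)$. In particular $D(Y)\subset D(H)$.

On the other hand,
$$L\sim_{\mathbb R}p_*(q''^*g^*A+N),$$
and the right side is effective if $A$ is chosen effective. A prime divisor $E\notin D(Y)$ of $W$ is either contained in $p_*N$ or vertical over $Z$. In the second case we choose $A$ to contain its image. In both cases $L$ is equivalent to an effective divisor containing $E$, so $E\notin D(H)$. Hence $D(H)=D(Y)$. ∎

**Claim 2.3.** *Let $H_0$ be nef and big on $W$. Then $D(H)\subset D(H_0)$ for every nef and big $H$ sufficiently close to $H_0$ in $N^1(W)$.*

*Proof.* Write $H_0/\mu(H_0)\equiv A+B_0$, where $A$ is a general ample $\mathbb Q$-divisor, $B_0\ge0$, the pair $(W,A+B_0)$ is klt, and the components of $B_0$ span $N^1(W)$. This is possible by Kodaira's lemma, after splitting small multiples of general very ample divisors off the ample part. Let $U$ be the span of these components.

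The map $B\mapsto K_W+A+B$ from $U$ to $N^1(W)$ is open. For $B$ near $B_0$ we have $B\ge0$ and $(W,A+B)$ is klt. By (B2), the pseudo-effective cone therefore coincides with a polyhedron near $L_0=L(H_0)$.

Consequently $2L-L_0$ is pseudo-effective whenever $L$ is pseudo-effective and close enough to $L_0$. This applies to $L=L(H)$ for $H$ near $H_0$. If $L_0-\epsilon E$ is pseudo-effective, then so is
$$L-\tfrac\epsilon2E=\tfrac12(L_0-\epsilon E)+\tfrac12(2L-L_0).$$
Thus $E\notin D(H_0)$ implies $E\notin D(H)$. ∎

**Claim 2.4.** *If $D(H)\subset D(H_0)$, then $D(aH+bH_0)=D(H)$ for all $a>0$ and $b\ge0$.*

*Proof.* We may assume $\mu(H)=\mu(H_0)=1$ and $a+b=1$. Let $\gamma$ be the form attached to $H$ by Claim 2.2. The class $L(H_0)$ is represented by an effective divisor. By definition none of its components lies in $D(H_0)$, so none lies in $D(H)$. Hence $\gamma(L(H_0))=0$.

The class
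$$L=K_W+aH+bH_0=aL(H)+bL(H_0)$$
is pseudo-effective, and it is not big since $\gamma(L)=0$. So $L=L(aH+bH_0)$.

If $E\in D(H)$, then $\gamma(L-\epsilon E)<0$ for all $\epsilon>0$. If $E\notin D(H)$, then some $L(H)-\epsilon E$ is pseudo-effective, and so is $L-a\epsilon E$. ∎

**Claim 2.5.** *Let $D\in\mathcal P(F)^G$ have base $K$. Then $K$ has a $G$-model, and $D=D(H)$ for a $G$-invariant nef and big class $H$ on a $G$-model of $F$.*

*Proof.* Take a $G$-model $W$. The closures of the general fibers of the rational map defined by $K$ sweep out a subvariety of the Hilbert scheme of $W$. Its closure is $G$-stable and has function field $K$. An equivariant resolution of it is a $G$-model $Z$ of $K$. After an equivariant blowup, $f:W\to Z$ is a morphism. Let $W_K$ be its generic fiber.

Write $D=D(Y)$. By Remark 1.2, the base scheme of the map $W_K\dashrightarrow\bar Y$ given by $V(D)$ is $G$-stable. Principalizing its closure equivariantly, we may assume that this map is a morphism $\psi$. Then
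$$K_{W_K}=\psi^*K_{\bar Y}+R,\qquad R\ge0.$$
Divisors exceptional over $W_K$ have positive discrepancy over $\bar Y$. So $D$ is the set of prime divisors of $W_K$ which are not components of $R$.

Let $\bar R$ be the closure of $R$, and put $M=m(\bar R-K_W)$ with $m$ as in Remark 1.2. The sheaf $\mathcal O_W(M)$ is $G$-linearized, and it is free and big on $W_K$. Its relative base ideal is thus $G$-stable and trivial on $W_K$. We principalize this ideal equivariantly and replace $M$ by its $f$-free part. Now
$$K_W+\tfrac1mM=\bar R+B$$
with $B$ a vertical $\mathbb Q$-divisor.

Let $A$ be an ample divisor on $Z$ with $G$-invariant class, taking $A=0$ if $Z$ is a point. For $c\gg0$ the class $H=\frac1mM+cf^*A$ is invariant, nef and big, and $B+(c-1)f^*A$ is pseudo-effective. Hence
$$L=K_W+H=\bar R+f^*A+(\text{pseudo-effective}).$$
So $L-\epsilon E$ is pseudo-effective for small $\epsilon$ if $E$ is vertical or a component of $\bar R$, that is, if $E\notin D$.

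Finally, $W_K\dashrightarrow Y$ is a birational contraction. Restricting to $W_K$, pushing forward to $Y$ and taking the degree with respect to an ample divisor defines a linear form on $N^1(W)$. It is nonnegative on pseudo-effective classes, zero on $L$, and positive on each $E\in D$. Therefore $L$ is not big, $L=L(H)$, and $D(H)=D$. ∎

*End of the proof of Theorem 1.4.* Put $\mathcal P=\mathcal P(F)^G$. If $H$ is an invariant nef and big class on a $G$-model, then $D(H)\in\mathcal P$. In particular $\mathcal P\neq\emptyset$.

Give $\mathcal P$ the topology whose open sets are the downward closed sets. Let $\nu:|\mathcal P|\to\mathcal P$ send the interior of a simplex $D_0\subsetneq\cdots\subsetneq D_r$ to $D_0$. By McCord[19], Theorem 2, $\nu$ is a weak homotopy equivalence.

Let $Q\subset\mathcal P$ be finite and nonempty. By Claim 2.5 we choose, on a single $G$-model, invariant nef and big classes $H_q$ with $D(H_q)=q$ for $q\in Q$. Let $\Sigma\supset|Q|$ be the full simplex with vertex set $Q$, and define
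$$\delta:\Sigma\to\mathcal P,\qquad\delta(\lambda)=D\Big(\sum_{q\in Q}\lambda_qH_q\Big).$$
This map is continuous by Claim 2.3. If the support of $\lambda$ is a chain, repeated use of Claim 2.4 shows that $\delta(\lambda)$ is its least element. Thus $\delta$ agrees with $\nu$ on $|Q|$.

Since $\Sigma$ is contractible, the restriction of $\nu$ to $|Q|$ is null-homotopic. Since $\nu$ is a weak equivalence, so is the inclusion $|Q|\to|\mathcal P|$. Every map from a sphere to $|\mathcal P|$ lands in some $|Q|$. Hence $|\mathcal P|$ is weakly contractible, and contractible by Whitehead's theorem. ∎

## §3. Groups of Birational Maps

The group $\operatorname{Bir}(X)$ acts on $|\mathcal P(F)|$. It preserves the order, so the stabilizer of a simplex fixes each of its vertices.

Recall that $\mathbf H\mathfrak F$ is the smallest class of groups which contains the finite groups, and which contains every group acting cellularly on a finite dimensional contractible complex with stabilizers in the class. By Kropholler[16] and Kropholler–Mislin[17]:

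- it is closed under subgroups and extensions;
- it contains all countable linear groups and all countable abelian groups;
- each of its members of type $FP_\infty$ has a finite dimensional classifying space for proper actions.

**Theorem 3.1.** *For any variety $X$, every countable subgroup $\Gamma\subset\operatorname{Bir}(X)$ belongs to $\mathbf H\mathfrak F$. In particular, every torsion-free subgroup of type $FP_\infty$ has finite cohomological dimension.*

*Proof.* We use induction on $\dim X$, the case of a point being trivial.

Suppose $X$ is uniruled. By Theorem 1.4 it suffices to treat the stabilizer $\Gamma_D$ of a Fano structure $D$, say with base $K$. Its image in $\operatorname{Aut}(K/k)$ is in $\mathbf H\mathfrak F$ by induction. The kernel embeds in $GL_K(V(D))$ by Remark 1.2(iii), so it is in $\mathbf H\mathfrak F$ too.

Suppose $X$ is not uniruled. By Prokhorov–Shramov[20], §4, it is birational to a $\mathbb Q$-factorial terminal projective variety $X'$ on which every birational self-map is an isomorphism in codimension one. So $\Gamma$ acts linearly on $N^1(X')$. The kernel preserves an ample class, and therefore lies in an algebraic group. By Chevalley's theorem, that group is an iterated extension of a linear, an abelian and a finite group. ∎

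For example, Thompson's group $F$ is torsion-free, of type $FP_\infty$ and of infinite cohomological dimension (Brown–Geoghegan[5]). So it embeds in no Cremona group over $k$.

From now on $X$ is rationally connected. Every field between $k$ and $F$ other than $k$ is then the function field of a rationally connected, hence uniruled, variety. This lets us iterate Theorem 1.4 down to $k$.

**Definition 3.2.** A *Fano flag* is a chain of fields $F=K_0\supsetneq K_1\supsetneq\cdots\supsetneq K_l=k$ together with Fano structures $D_j\in\mathcal P(K_{j-1})$ with base $K_j$, for $1\le j\le l$.

**Theorem 3.3.** *Let $G$ be an algebraic group acting on a model. Let $\Lambda$ be a group which contains $G(k)$ as a normal subgroup and acts on $F$ over $k$, extending the action of $G$. Then $\Gamma=\Lambda/G(k)$ satisfies*
$$\operatorname{cd}\Gamma\le d_n+\sup_\Phi\operatorname{cd}\Gamma_\Phi,$$
*where $\Phi$ runs over the $G$-invariant Fano flags and $\Gamma_\Phi$ is the stabilizer of $\Phi$.*

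*Proof.* For a cellular action on a contractible complex one has
$$\operatorname{cd}\Gamma\le\sup_\sigma(\dim\sigma+\operatorname{cd}\Gamma_\sigma)$$
(Brown[4], VIII.2, Exercise 4). The action of $\Gamma$ on $|\mathcal P(F)^G|$ therefore gives
$$\operatorname{cd}\Gamma\le\rho_n-1+\sup_{D\in\mathcal P(F)^G}\operatorname{cd}\Gamma_D.$$
Let $K$ be the base of such a $D$. If $K=k$, then $D$ is itself a flag. Otherwise $K$ has a $G$-model by Claim 2.5, and we apply induction on $n$ to the action of $\Lambda_D$ on $K$. ∎

To use this inequality we have to recognize the maps which fix a flag. Take $X$ normal and projective, with a very ample divisor $A$. For a finite family $S$ of elements of $F$, let $P(S)$ be the least effective Weil divisor bounding their poles, and put $h(S)=P(S)\cdot A^{n-1}$. Then
$$h(f+f'),\ h(ff')\le h(f)+h(f'),\qquad h(1/f)=h(f),$$
and $h(MM')\le h(M)+h(M')$ for matrices. So for $g\in\operatorname{Bir}(X)$ and $e\ge0$ the set
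$$F_e(g)=\{f\in F:\ h(g^if)=O(|i|^e)\text{ as }i\to\pm\infty\}$$
is a subfield of $F$. The degree of $g$ is $\deg g=h(gx_1,\dots,gx_N)$, where the $x_a$ are affine coordinates for the embedding by $|A|$.

**Lemma 3.4.** *Let $g$ fix a Fano flag $(K_j,D_j)_{j\le l}$. Then $K_{l-1}\subset F_0(g)$. Moreover, $K_j\subset F_e(g)$ implies $K_{j-1}\subset F_{e+1}(g)$.*

*Proof.* Let $s=(s_0,\dots,s_r)$ be a $K_j$-basis of $V(D_j)$, written as a column. Then $gs=Ms$ for a matrix $M$ over $K_j$. For $i>0$,
$$\frac{g^is}{s_0}=g^{i-1}(M)\cdots g(M)\,M\,\frac s{s_0},$$
and so
$$h(g^is/s_0)\le h(s/s_0)+\sum_{t=0}^{i-1}h(g^tM).$$
The sum vanishes if $K_j=k$, and is $O(i^{e+1})$ if $K_j\subset F_e(g)$. The function $g^i(s_a/s_0)$ is a ratio of two entries of $g^is/s_0$, so it obeys the same estimate up to a factor 2. The same holds with $g^{-1}$ in place of $g$. Since the $s_a/s_0$ generate $K_{j-1}$ over $K_j$, the lemma follows. ∎

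**Theorem 3.5.** *Let $X$ be rationally connected of dimension $n$, and let $\Gamma\subset\operatorname{Bir}(X)$ be a subgroup in which no element $g\ne1$ has $\deg g^i=O(i^{n-1})$. Then $\operatorname{cd}\Gamma\le d_n$. This holds in particular if all nontrivial elements of $\Gamma$ have first dynamical degree greater than 1.*

*Proof.* A flag has length $l\le n$. By Lemma 3.4, an element $g$ fixing it has $F=F_{n-1}(g)$, and so $\deg g^i=O(i^{n-1})$. Hence all flag stabilizers in $\Gamma$ are trivial. Apply Theorem 3.3 with $G=1$. ∎

**Remark 3.6.** (i) For $n=2$ the theorem says that a group of plane Cremona transformations whose nontrivial elements have quadratic or exponential degree growth has cohomological dimension at most 8. The group $\mathbb Z^8$ of translations of a general rational elliptic surface attains the bound. If such a group is a lattice in $O(m,1)$, then $m\le9$. A subgroup of finite index in the automorphism group of a general Coble surface attains $m=9$ (cf. Cantat–Dolgachev[7]).

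(ii) The maps $(x,y)\mapsto(x,f(x)y)$, with $f$ a ratio of monic polynomials, form a free abelian group of infinite rank. Its nontrivial elements have linear degree growth. So the hypothesis of Theorem 3.5 cannot be weakened to unbounded growth. This group also acts freely on any $\operatorname{Bir}(\mathbb P^2)$-complex whose stabilizers are algebraic groups. No such complex is both contractible and finite dimensional, which is why we pass to generic fibers.

## §4. Groups of Automorphisms

Let $\operatorname{PsAut}(X)\supset\operatorname{Aut}(X)$ be the group of birational self-maps of $X$ which are isomorphisms in codimension one.

**Theorem 4.1.** *Let $X$ be a normal $\mathbb Q$-factorial rationally connected projective variety of dimension $n$. The image of $\operatorname{PsAut}(X)$ in $GL(N^1(X))$ has virtual cohomological dimension at most $d_n$.*

*Proof.* The image preserves the lattice of classes of Weil divisors, so it has a torsion-free subgroup $\Gamma$ of finite index. Let $\Lambda$ be the preimage of $\Gamma$ in $\operatorname{PsAut}(X)$. The kernel $G$ of the action on $N^1(X)$ preserves an ample class. It is therefore an algebraic group of automorphisms of $X$, and it acts on an equivariant resolution.

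We have $\Gamma=\Lambda/G(k)$. By Theorem 3.3 it suffices to show that every $g\in\operatorname{PsAut}(X)$ which fixes a Fano flag has finite order on $N^1(X)$.

*Step 1.* We claim that for $f\in F_1(g)$, the class $P$ of the polar divisor of $f$ has a finite orbit under $g$. In particular $F_1(g)=F_0(g)$.

Since $g$ is an isomorphism in codimension one, $g^iP$ is the class of the polar divisor of $g^if$. On the pseudo-effective cone, any norm is bounded by a multiple of the degree. Hence $\|g^iP\|=O(|i|)$.

On the lattice spanned by the $g^iP$, all eigenvalues of $g$ thus have modulus one. They are roots of unity by Kronecker's theorem. So some power $u$ of $g$ is unipotent on this lattice, and $(u-1)^2=0$ there by the growth bound. Then
$$u^iP=P+i(u-1)P$$
is pseudo-effective for every $i\in\mathbb Z$. The pseudo-effective cone contains no line, so $uP=P$.

*Step 2.* By Lemma 3.4 and Step 1, $K_j\subset F_0(g)$ implies $K_{j-1}\subset F_1(g)=F_0(g)$. Going up the flag we obtain $F=F_0(g)$.

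Every very ample class is the class of a polar divisor, so it has a finite orbit by Step 1. These classes span $N^1(X)$. Hence $g$ has finite order on $N^1(X)$. ∎

The next statement concerns birational maps which need not be pseudo-automorphisms of the given variety.

**Theorem 4.2.** *Let $X$ be rationally connected of dimension $n$. Let $X\dashrightarrow S$ be a dominant map whose generic fiber is birational to a torsor $T_0$ under an abelian variety $B$ over $k(S)$. Then $B(k(S))$ has rank at most $d_n$.*

*Proof.* A subgroup $\mathbb Z^r\subset B(k(S))$ acts on $F$ by translations and has cohomological dimension $r$. By Theorem 3.3 it suffices to show that the translation $g$ by a point $a$ of infinite order fixes no Fano flag $(K_j,D_j)$. Suppose that it does.

Replacing $a$ by a multiple, we may assume that the Zariski closure $B'$ of $\mathbb Za$ is a nonzero abelian subvariety. Let $K$ be the function field of $T_0/B'$. Then $F=K(T)$ for a torsor $T$ under $B'_K$, and $g$ fixes $K$ pointwise.

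Take the least $j$ with $K_j\subset K$. Then $j\ge1$, and $g$ acts $K_j$-linearly on $V(D_j)$. Since $K_{j-1}\not\subset K$, the ratios of a basis of $V(D_j)$ define a nonconstant rational map from $T$ to a projective space over $K$. This map is equivariant for a linear action of $g$. So a member $M\neq0$ of its mobile linear system satisfies $g^*M\sim M$.

Over $\bar K$, the homomorphism $b\mapsto t_b^*M-M$ from $B'$ to its dual kills $a$, and is therefore zero. Thus $M$ is numerically trivial. This is absurd, since $M$ is effective and nonzero. ∎

**Remark 4.3.** (i) Both theorems are sharp for $n=2$, by Remark 3.6(i). For rational surfaces Theorem 4.2 is classical, and Theorem 4.1 can also be extracted from the classical representation of the automorphism group in a Coxeter group of type $E_m$. The complex $|\mathcal P(F)|$ takes the place of that Coxeter group in higher dimension.

(ii) "Rationally connected" cannot be weakened to "uniruled". Non-isotrivial elliptic surfaces over curves of large genus have arbitrarily large Mordell–Weil rank, and one can multiply them by $\mathbb P^1$.

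We end with two questions which our argument leaves open.

**Problem 1.** What is the optimal bound in Theorem 4.1 for $n\ge3$? Is it polynomial in $n$?

**Problem 2.** Is the fixed locus in $|\mathcal P(F)|$ of an arbitrary subgroup of $\operatorname{Bir}(X)$ either empty or contractible? Theorem 1.4 settles only the case of algebraic subgroups.
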